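\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsthm,amsmath,amsfonts,amssymb,dsfont}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\one}{\mathds{1}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\eGP}{e_{\rm GP}}
\renewcommand{\phi}{\varphi}
\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}

\title[Rapidly rotating 3D Bose gases]{The range of validity of Gross--Pitaevskii theory for rapidly rotating 3D Bose gases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study a 3D Bose gas of density $\rho$ in a uniform magnetic field $B$, or equivalently at critical rotation, in the thermodynamic limit. The pair potential is repulsive, has finite range and scattering length $a$, and may have a hard core. We prove that, as $\rho$ and $B$ tend to zero, the ground state energy above the Landau energy is asymptotic to its Gross--Pitaevskii value if and only if $\rho/(aB^2)\to\infty$. This is the threshold predicted for the quantum melting of the lattice of vortex lines. Our result includes a many-body derivation of the Abrikosov energy in the whole window $a\rho\ll B\ll\sqrt{\rho/a}$. Beyond the threshold, and down to densities given by any power of $B$, we show that the energy density is of order $\rho^3/B^2$, as for free fermions.
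\end{abstract}

\maketitle

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

A rotating Bose--Einstein condensate carries its angular momentum in quantized vortex lines. Gross--Pitaevskii (GP) theory describes them well when there are many particles for each vortex. At very fast rotation the vortex lattice is expected to give way to a strongly correlated state (see the reviews~\cite{Cooper-08,Fetter-09}). It has remained open to locate the limits of GP theory starting from the many-body Schr\"odinger operator, see~\cite[Section~5.4.1]{Yngvason-14}. We settle this question for the ground state energy of the bulk three-dimensional gas.

\medskip

For $x\in\R^3$ we write $\zeta=x^1+ix^2$ and $z=x^3$. In a transverse harmonic trap rotating at the trap frequency, the centrifugal and confining forces cancel. What remains is a uniform magnetic field $B>0$, and the one-body operator is
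\[
h=-\nabla_A^2-B,\qquad \nabla_A=\nabla-iA,\qquad A(x)=\tfrac B2(-x^2,x^1,0).
\]
We have subtracted the Landau energy $B$, so that
\begin{equation}\label{eq:D}
\langle u,hu\rangle=\int_{\R^3}|Du|^2,\qquad Du:=\Big(\partial_1u+i\partial_2u+\tfrac B2\zeta u,\ \partial_zu\Big).
\end{equation}
The many-body Hamiltonian is
\begin{equation}\label{eq:HN}
H_N=\sum_{j=1}^Nh_j+\sum_{1\le i<j\le N}v(x_i-x_j),
\end{equation}
defined as a quadratic form on symmetric functions in $H^1_0(\Lambda_L^N)$, with $\Lambda_L=(-L/2,L/2)^3$. We assume throughout that
\begin{equation}\label{eq:v}
v:\R^3\to[0,\infty]\ \text{is measurable and radial},\quad v\not\equiv0,\quad v(x)=0\ \text{for}\ |x|>R_0.
\end{equation}
Its scattering length $a\in(0,R_0]$ is characterized by
\begin{equation}\label{eq:scatt}
\min\left\{\int_{|x|<r}\Big(|\nabla f|^2+\tfrac12v|f|^2\Big)\ :\ f=1\text{ on }|x|=r\right\}=\frac{4\pi a}{1-a/r},\qquad r>R_0,
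\end{equation}
and the minimizer $f_r$ is radial with $0\le f_r\le1$, see~\cite[Appendix~C]{LSSY-05}. The model to be compared with~\eqref{eq:HN} is the GP functional
\begin{equation}\label{eq:GP}
\cE(u)=\int_{\R^3}\Big(|Du|^2+4\pi a|u|^4\Big).
\end{equation}

At density $\rho$ the healing length is $(a\rho)^{-1/2}$, and there are $B/2\pi$ vortex lines per unit area. Up to a factor $2\pi$, the number of particles per vortex line and per healing length is
\begin{equation}\label{eq:nu}
\nu:=\Big(\frac{\rho}{aB^2}\Big)^{1/2}.
\end{equation}
A Lindemann criterion predicts that the lattice of vortex lines melts when $\nu$ is of order one, see~\cite[Section~2.6]{Cooper-08} and the references given there.

\medskip

Let us recall what is known rigorously. For $B=0$ the energy density of the dilute gas is asymptotic to $4\pi a\rho^2$~\cite{Dyson-57,LieYng-98}. Lieb and Seiringer~\cite{LieSei-06} derived GP theory for trapped gases at fixed rotation speed and fixed coupling $Na$ (see also~\cite{NamRouSei-16}), a limit in which the number of vortices does not grow. For rapid rotation in anharmonic traps, the leading Thomas--Fermi energy was obtained in~\cite{BCPY-08}; it does not see the vortex lattice. Two further works concern flat clouds, whose axial motion is frozen. Lieb, Seiringer and Yngvason~\cite{LieSeiYng-09} start from a 2D model with contact interaction in the lowest Landau level, and prove that GP theory holds at large filling factor. Lewin and Seiringer~\cite{LewSei-09} derive this model from the full Hamiltonian, with errors that grow with $N$.

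The difficulty in the bulk is that the energy per particle to be computed, of order $a\rho$, can be arbitrarily small compared with $B$. One cannot afford to lose a fixed fraction of the magnetic kinetic energy, nor to impose the usual Neumann conditions, which create states below the Landau energy. In addition, the axial motion has no gap and the interparticle distance may be much larger than the magnetic length $B^{-1/2}$.

We prove that, in the dilute limit $\rho,B\to0$, the GP energy is correct exactly when
\begin{equation}\label{eq:range}
\boxed{aB^2\ll\rho.}
\end{equation}
No projection onto a Landau level is assumed. We also find the order of the energy when~\eqref{eq:range} fails.

\section{Main results}

\subsection{Statements}

The two energies per unit volume are
\[
e(\rho,B):=\lim_{\substack{L\to\infty\\ N/L^3\to\rho}}\frac{\inf\operatorname{spec}H_N}{L^3},
\qquad
\eGP(\rho,B):=\lim_{L\to\infty}\ \inf_{\substack{u\in H^1_0(\Lambda_L)\\ \|u\|^2=\rho L^3}}\frac{\cE(u)}{L^3}.
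\]
We write $\eGP(\rho,B;a')$ when $a$ is replaced by $a'$ in~\eqref{eq:GP}. Norms without an index are $L^2$ norms. Unless otherwise stated, $c$ and $C$ are universal positive constants.

\begin{theorem}[\textbf{Validity and breakdown of GP theory}]\label{thm:main}\mbox{}\\
Let $v$ satisfy~\eqref{eq:v} and let $\rho_n,B_n>0$ tend to zero. Then
\begin{equation}\label{eq:iff}
\boxed{\lim_{n\to\infty}\frac{e(\rho_n,B_n)}{\eGP(\rho_n,B_n)}=1\quad\Longleftrightarrow\quad\lim_{n\to\infty}\frac{\rho_n}{aB_n^2}=\infty.}
\end{equation}
Moreover, along any such sequence, with $\nu_n$ as in~\eqref{eq:nu},
\begin{equation}\label{eq:gain}
\frac{e(\rho_n,B_n)}{\eGP(\rho_n,B_n)}\le1-\frac{c}{1+\nu_n}+o(1).
\end{equation}
\end{theorem}

The ratio $B_n/(a\rho_n)$ is arbitrary here. In particular the theorem covers the crossover $B\sim a\rho$, where the vortex cores begin to overlap and all Landau levels contribute.

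\begin{theorem}[\textbf{Order of the energy in all regimes}]\label{thm:order}\mbox{}\\
Let $v$ satisfy~\eqref{eq:v} and let $p\ge2$. There are $\delta,C_p>0$, depending only on $v$ and $p$, such that for $0<B\le\delta$ and $B^p\le\rho\le\delta$,
\begin{equation}\label{eq:order}
\boxed{c\min\Big\{a\rho^2,\frac{\rho^3}{B^2}\Big\}\le e(\rho,B)\le C_p\min\Big\{a\rho^2,\frac{\rho^3}{B^2}\Big\}.}
\end{equation}
The lower bound does not require $\rho\ge B^p$.
\end{theorem}

Up to a constant, $\rho^3/B^2$ is the kinetic energy density of free fermions in the lowest Landau band~\cite{LieSolYng-94}. One may picture a flux tube as a 1D Bose gas with density $\rho/B$ and coupling $aB$. Its Lieb--Liniger parameter~\cite{LieLin-63} is $\nu^{-2}$, and the two terms in~\eqref{eq:order} correspond to weak coupling and to impenetrable bosons. Both theorems are statements about the energy. They do not assert that a phase transition occurs at some value of $\nu$.

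\subsection{The Abrikosov regime}

Let $\Sigma_r$ be a square of side $r$ in the complex plane, and let $\beta_r$ be the infimum of
\[
\frac{|\Sigma_r|\int_{\Sigma_r}|u|^4}{\big(\int_{\Sigma_r}|u|^2\big)^2}
\]
over nonzero $u\in L^4(\Sigma_r)$ with $e^{|\zeta|^2/2}u$ holomorphic. The theta function of the triangular lattice gives a function of this form with periodic modulus~\cite{AftBlaNie-06}. Its ratio over a period cell is Abrikosov's constant $\beta_\triangle\simeq1.1596$. Di~Fratta and Slastikov~\cite{DiFSla-26} have recently shown that $\sup_r\beta_r=\beta_\triangle$, using a Gaussian minorant theorem from a 2026 OpenAI preprint (see also~\cite{Cheng-26}). This identity enters only the last assertion below.

\begin{corollary}[\textbf{Many-body derivation of the Abrikosov energy}]\label{cor:Ab}\mbox{}\\
Let $\rho,B\to0$ with $a\rho\ll B\ll\sqrt{\rho/a}$. Then all limit points of $e(\rho,B)/(4\pi a\rho^2)$ lie between $\sup_r\beta_r$ and $\beta_\triangle$. By~\cite{DiFSla-26}, therefore,
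\[
e(\rho,B)=4\pi\beta_\triangle\,a\rho^2\,(1+o(1)).
\]
\end{corollary}

\subsection{Strategy of proof}

Our first observation is that Dyson's inequality~\cite{Dyson-57,LieYng-98} survives when the gradient is replaced by
\[
D_0f:=(\partial_1f+i\partial_2f,\ \partial_zf),
\]
although $D_0$ annihilates all holomorphic functions of $\zeta$. This produces the scattering length without using any of the Landau energy.

\begin{lemma}[\textbf{Dyson inequality for $D_0$}]\label{lem:Dyson}\mbox{}\\
Let $R\ge2R_0$ and let $\langle f\rangle_R$ be the mean of $f\in H^1(\{|x|<R\})$ over $\{R/2<|x|<R\}$. Then
\[
\int_{|x|<R}\Big(|D_0f|^2+\tfrac12v|f|^2\Big)\ge4\pi a\,|\langle f\rangle_R|^2.
\]
\end{lemma}

\begin{proof}
Let $F(r)$ be the mean of $f$ over the sphere $|x|=r$, and let $n=x/|x|$. We have
\[
(n^1-in^2)(\partial_1+i\partial_2)f+n^3\partial_zf=n\cdot\nabla f+i(n^1\partial_2-n^2\partial_1)f.
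\]
The last term is an azimuthal derivative and has spherical mean zero. Since $(n^1-in^2,n^3)$ is a unit vector, $|F'(r)|^2$ is at most the spherical mean of $|D_0f|^2$. Also, $|F(r)|^2$ is at most that of $|f|^2$. By~\eqref{eq:scatt} applied to $F(|x|)$, the integral is at least $4\pi a|F(r)|^2$ for each $r\in(R/2,R)$. It remains to average in $r$ and use Jensen's inequality.
\end{proof}

We apply this in needle-shaped cells parallel to the field. They must be thinner than the magnetic length, shorter than the healing length, and still contain many particles. Such cells exist precisely when $\nu\gg1$. This leads to

\begin{lemma}[\textbf{Lower bound}]\label{lem:lower}\mbox{}\\
For every $\eps>0$ there is $\delta>0$, depending only on $\eps$, with the following property. If $0<a'\le a$ and
\begin{equation}\label{eq:hyp}
B\,(a'/\rho)^{1/2}\le\delta,\qquad R_0\le\delta\,(a'/\rho)^{1/4},
\end{equation}
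then $e(\rho,B)\ge(1-\eps)\,\eGP(\rho,B;a')$.
\end{lemma}

The freedom to take $a'<a$ gives the lower bound of Theorem~\ref{thm:order} as well. As in~\cite{LieSeiSol-05,LieSei-06}, only the high-energy part of $h$ is spent in the Dyson inequality. We then keep one mode per cell and use its Husimi function as a de Finetti measure. This follows the coherent state method of~\cite{LieSei-06,LieSeiYng-09}, and the scheme of~\cite{LewNamRou-16,LewNamRou-17} in which the passage to finitely many modes is paid for with kinetic energy.

For upper bounds we use two trial states.

\begin{lemma}[\textbf{Upper bound by a squeezed condensate}]\label{lem:upper1}\mbox{}\\
For every $\eps>0$ there is $\delta>0$, depending only on $\eps$ and $v$, such that for $0<\rho,B\le\delta$,
\[
e(\rho,B)\le\Big(1+\eps-\frac{c}{1+\nu}\Big)\eGP(\rho,B).
\]
\end{lemma}

No information on the vortex pattern of the GP minimizer is needed. The gain comes from the fact that the square of a magnetic heat kernel is, up to a constant, a heat kernel for the field $2B$.

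\begin{lemma}[\textbf{Upper bound by Laughlin states}]\label{lem:upper2}\mbox{}\\
For every $p\ge2$ there are $\delta,C_p>0$, depending only on $p$ and $v$, such that $e(\rho,B)\le C_p\,\rho^3/B^2$ whenever $0<B\le\delta$ and $B^p\le\rho\le aB^2$.
\end{lemma}

\medskip

\noindent{\bf Organization of the paper.} Section~\ref{sec:prelim} collects standard facts and a truncation lemma for the GP functional. In Section~\ref{sec:cells} we bound $H_N$ below by a cell Hamiltonian, from which Lemma~\ref{lem:lower} is deduced in Section~\ref{sec:lower}. The trial states are built in Section~\ref{sec:upper}, and the theorems follow in Section~\ref{sec:final}. Corollary~\ref{cor:Ab} is proved in Appendix~\ref{sec:app}.

\section{Preliminaries and truncation of the GP functional}\label{sec:prelim}

\noindent{\bf Thermodynamic limits.} Magnetic translations let us fill space with copies of a state given in a cube, leaving corridors of width $R_0$. The usual argument~\cite{Ruelle-69} then shows that $e$ and $\eGP$ exist and are convex and nondecreasing in $\rho$. It also shows that
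\begin{equation}\label{eq:tiling}
\langle H\rangle_\Gamma\ge(L+R_0)^3\,e\Big(\frac{\langle\cN\rangle_\Gamma}{(L+R_0)^3},B\Big),\qquad
\cE(u)\ge L^3\,\eGP\Big(\frac{\|u\|^2}{L^3},B\Big)
\end{equation}
for every Fock space state $\Gamma$ and every function $u$ in a cube of side $L$, with Dirichlet conditions. Here $H=\bigoplus_NH_N$ and $\cN$ is the number operator. All densities at which we use these facts are below close packing.

Multiplying $u$ by a constant gives $\eGP(\lambda\rho,B)\le\lambda^2\eGP(\rho,B)$ for $\lambda\ge1$. Jensen's inequality and the triangular trial function give
\begin{equation}\label{eq:GP-bounds}
4\pi a\rho^2\le\eGP(\rho,B)\le4\pi\beta_\triangle a\rho^2.
\end{equation}

\medskip

\noindent{\bf Heat kernel.} By Mehler's formula, $S_t=e^{-th}$ has the kernel
\begin{equation}\label{eq:Mehler}
S_t(x,x')=\sigma_t\exp\Big(-\frac B4\coth(Bt)|\zeta-\zeta'|^2-\frac{(z-z')^2}{4t}+\frac{iB}2\operatorname{Im}(\zeta\overline{\zeta'})\Big),
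\end{equation}
where
\begin{equation}\label{eq:sigma}
\sigma_t=\frac{Be^{Bt}}{4\pi\sinh(Bt)\sqrt{4\pi t}}\ge\frac{cB}{\sqrt t}.
\end{equation}
We have $\int|S_t(x,x')|\,dx'=e^{Bt}/\cosh(Bt)\le2$ and
\[
D_xS_t(x,x')=\Big(\frac B2(1-\coth Bt)(\zeta-\zeta'),\ -\frac{z-z'}{2t}\Big)S_t(x,x').
\]
Since $B(\coth Bt-1)\le1/t\le B\coth Bt$, it follows that $\int|D_xS_t(x,x')|\,dx'\le Ct^{-1/2}$. The moduli of these kernels depend only on $x-x'$. Writing $1-S_t=\int_0^t(DS_s)^*D\,ds$, we obtain, uniformly in $B$,
\begin{equation}\label{eq:heat}
\|S_tu\|_r\le2\|u\|_r\quad(1\le r\le\infty),\qquad\|(1-S_t)u\|_1\le C\sqrt t\,\|Du\|_1.
\end{equation}

\medskip

\noindent{\bf Truncation.} Given $\rho>0$ and $K\ge1$, define on $L^2(\R^3)$
\[
h_K:=\min\{h,Ka\rho\},\qquad\cE_K(w):=\langle w,h_Kw\rangle+4\pi a\int|w|^2\min\{|w|^2,K\rho\}.
\]
Clearly $\cE_K\le\cE$. The next lemma is an approximate converse.

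\begin{lemma}[\textbf{Removing the truncation}]\label{lem:trunc}\mbox{}\\
For every $\eps\in(0,1)$ there is an integer $K$, depending only on $\eps$, such that for all $a,\rho,B>0$ and $w\in L^2(\R^3)$ one can find $u$ with
\[
\cE(u)\le(1+\eps)\cE_K(w),\quad a\rho\|u-w\|^2\le\eps^2\cE_K(w),\quad\|u\|\le\|w\|,\quad\|u\|_\infty^2\le4K\rho.
\]
\end{lemma}

\begin{proof}
Let $J$ be a large integer, $K=J^{2J+2}$ and $E=\cE_K(w)$. For $M\in\{J^2,J^4,\dots,J^{2J}\}$, write $w=w_1+w_2+w_3$, where the three terms are the restrictions of $w$ to
\[
\{|w|^2\le M\rho\},\qquad\{M\rho<|w|^2\le J^2M\rho\},\qquad\{|w|^2>J^2M\rho\}.
\]
The middle sets are disjoint for different $M$, so we can fix $M$ with $a\|w_2\|_4^4\le E/J$. Put
\[
t=(JMa\rho)^{-1},\qquad u=S_t(w_1+w_2).
\]
Then $\|u\|\le\|w\|$, and $\|u\|_\infty^2\le4K\rho$ by~\eqref{eq:heat}. Moreover,
\[
\|w_2\|^2\le\frac{\|w_2\|_4^4}{M\rho}\le tE,\qquad\|w_3\|^2\le\frac{E}{J^2Ma\rho}=\frac{tE}J.
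\]
Both $hS_t^2$ and $t^{-1}(1-S_t)^2$ are bounded by $\min\{h,1/t\}\le h_K$. Since $u=S_t(w-w_3)$, we get
\[
\|Du\|\le\langle w,h_Kw\rangle^{1/2}+(E/J)^{1/2},\qquad\|u-w\|\le2(tE)^{1/2}.
\]
Similarly $\|(1-S_t)w_1\|\le3(tE)^{1/2}$. As $\|(1-S_t)w_1\|_\infty\le3(M\rho)^{1/2}$, this gives $a\|(1-S_t)w_1\|_4^4\le81E/J$. From $u=w_1-(1-S_t)w_1+S_tw_2$ we deduce
\[
\|u\|_4\le\|w_1\|_4+C\big(E/(aJ)\big)^{1/4}.
\]
Hence $\cE(u)\le(1+CJ^{-1/4})E$ and $a\rho\|u-w\|^2\le4E/J$. It suffices to take $J$ large.
\end{proof}

\section{Reduction to a cell Hamiltonian}\label{sec:cells}

In this section and the next, the potential enters only through Lemma~\ref{lem:Dyson} and the bound $a\le R_0$. Both remain true if $a$ is decreased, so we simply write $a$ for the number $a'$ of Lemma~\ref{lem:lower}.

Fix $\eps\in(0,1/10)$, take $K$ from Lemma~\ref{lem:trunc}, and fix $\eta\le\eps^3/K^2$ with $1/\eta$ an integer. We assume~\eqref{eq:hyp} with $\delta=\eta^7$ and set
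\[
\ell=\eta^{-3/2}(a/\rho)^{1/4},\qquad\ell_z=\eta^2(a\rho)^{-1/2},\qquad R=\eta\ell,\qquad k=K/\eta.
\]
We tile $\R^3$ by cells $Q$ with side lengths $\ell,\ell,\ell_z$. Then
\begin{equation}\label{eq:param}
\rho|Q|=\frac1\eta,\qquad\frac{ak}{|Q|}=Ka\rho,\qquad B\ell^2\le\eta^4,\qquad\frac{\ell}{\ell_z}\le\eta,\qquad R\ge2R_0.
\end{equation}
Let $n_Q=\sum_j\one(x_j\in Q)$ and
\[
\omega(n):=n\big(\min\{n,k\}-1\big),\qquad n=0,1,2,\dots
\]
Note that $0\le\omega(n+1)-\omega(n)\le2k$.

\begin{lemma}[\textbf{Operator lower bound}]\label{lem:cell}\mbox{}\\
For all $N$, as quadratic forms,
\[
\sum_{j=1}^N(h_K)_j+\frac{4\pi a}{|Q|}\sum_Q\omega(n_Q)\le(1+C\eps)H_N+C\eps a\rho N.
\]
\end{lemma}

\begin{proof}
Errors will be measured with the one-body operator $\cR:=1+h/(a\rho)$.

\medskip

\noindent{\bf Local gauge.} For $y\in\R^3$ with transverse coordinate $\zeta_y$, let
\begin{equation}\label{eq:gauge}
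G_y(x)=\exp\Big(\tfrac B4|\zeta|^2-\tfrac B2\zeta\overline{\zeta_y}+\tfrac B4|\zeta_y|^2\Big).
\end{equation}
Then $|G_y|=e^{B|\zeta-\zeta_y|^2/4}$ and $D_0(G_yu)=G_yDu$. Let $G_Q$ correspond to the center of $Q$, so that $1\le|G_Q|^2\le e^{B\ell^2/4}$ on $Q$. For $u$ in the form domain of $h$, put $f=G_Qu$ on $Q$, denote its mean over $Q$ by $f_Q$, and set
\[
q_Q:=\int_Q\Big(\ell^2|\nabla_\perp f|^2+\ell_z^2|\partial_zf|^2\Big),\qquad\nabla_\perp=(\partial_1,\partial_2).
\]
Poincar\'e's inequality gives $\int_Q|f-f_Q|^2\le q_Q$. On $Q$ we have $|\nabla\log G_Q+iA|\le CB\ell$, hence $|\nabla_\perp f|\le C(|\nabla_Au|+B\ell|u|)$. Since $\|\nabla_Au\|^2=\langle u,(h+B)u\rangle$, it follows from~\eqref{eq:param} that
\begin{equation}\label{eq:qQ}
\sum_Qq_Q\le C\big\langle u,(B\ell^2+\ell_z^2h)u\big\rangle\le C\eta^4\langle u,\cR u\rangle.
\end{equation}
Introduce the orthonormal functions and the projector
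\[
\phi_Q=|Q|^{-1/2}\,\one_Q\,\frac{|G_Q|}{G_Q},\qquad\Pi=\sum_Q|\phi_Q\rangle\langle\phi_Q|.
\]
On $Q$ we have $\big|u-f_Q|Q|^{1/2}\phi_Q\big|\le|f-f_Q|+CB\ell^2|u|$, and therefore
\begin{equation}\label{eq:Pi}
1-\Pi\le C\eta^4\cR.
\end{equation}
We shall also use the one-dimensional Sobolev inequality in $z$. For a ball $\mathcal B\subset Q$ of radius $R$ it gives
\begin{equation}\label{eq:slab}
\int_{\mathcal B}|g|^2\le\frac{CR}{\ell_z}\int_Q\Big(|g|^2+\ell_z^2|\partial_zg|^2\Big).
\end{equation}

\medskip

\noindent{\bf One scatterer.} Let $Q^\circ=\{x\in Q:\operatorname{dist}(x,\partial Q)>R\}$. Take $y\in Q^\circ$, let $\mathcal B_y$ be the ball of radius $R$ around $y$, and let $\langle f\rangle_y$ be the mean of $f$ over $\{R/2<|x-y|<R\}$. By~\eqref{eq:slab} with $g=f-f_Q$,
\[
|\langle f\rangle_y-f_Q|^2\le\frac{Cq_Q}{R^2\ell_z}=\frac{Cq_Q}{\eta^2|Q|}.
\]
Also $|Q||f_Q|^2\ge\int_Q|u|^2-q_Q$ and $|\langle f\rangle_y|^2\ge(1-\eps)|f_Q|^2-\eps^{-1}|\langle f\rangle_y-f_Q|^2$. Lemma~\ref{lem:Dyson} and $|G_Q|^{-2}\ge1-\eps$ now yield
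\begin{equation}\label{eq:one}
\int_{\mathcal B_y}\Big(|Du|^2+\tfrac12v(\cdot-y)|u|^2\Big)\ge\frac{4\pi a}{|Q|}\Big((1-2\eps)\int_Q|u|^2-\frac{Cq_Q}{\eps\eta^2}\Big).
\end{equation}

\medskip

\noindent{\bf Many scatterers.} Call a set \emph{separated} if its points are at mutual distance at least $2R$. For a finite set $Y$, let $m_Q(Y)$ be the largest cardinality, not exceeding $k$, of a separated subset of $Y\cap Q^\circ$. Choose such a subset in each cell. The corresponding balls $\mathcal B_y$ are disjoint, and we denote their union by $\Omega$.

Let $\lambda=Ka\rho/\eps$ and $P=\one(h\le\lambda)$. The operator $-\partial_z^2$ commutes with $h$ and is bounded by $h$. Thus $\|DPu\|^2\le\lambda\|u\|^2$ and $\|\partial_zDPu\|^2\le\lambda^2\|u\|^2$. Since $\ell_z^2\lambda\le1$ and $kR/\ell_z\le K\eta$, Inequality~\eqref{eq:slab} gives
\[
\int_\Omega|DPu|^2\le CK\eta\lambda\|u\|^2\le C\eps^2a\rho\|u\|^2.
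\]
Splitting $u=Pu+(1-P)u$, we obtain
\[
(1-\eps)\int_\Omega|Du|^2\le\langle u,h(1-P)u\rangle+C\eps a\rho\|u\|^2.
\]
On the other hand, $h_K+h(1-P)\le(1+\eps)h$ by the choice of $\lambda$. We sum~\eqref{eq:one} over the chosen points. By~\eqref{eq:param} and~\eqref{eq:qQ}, the terms containing $q_Q$ add up to at most $CK\eps^{-1}\eta^2a\rho\langle u,\cR u\rangle$. We conclude that, for every $Y$,
\begin{equation}\label{eq:onebody}
h_K+(1-3\eps)\frac{4\pi a}{|Q|}\sum_Qm_Q(Y)\one_Q\le(1+C\eps)h+\frac12\sum_{y\in Y}v(\cdot-y)+C\eps a\rho.
\end{equation}

\medskip

\noindent{\bf Counting.} Define a set $Z(Y)$ as follows. It contains $Q\setminus Q^\circ$ for every cell. If $m_Q(Y)<k$, it also contains the points of $Q$ at distance less than $2R$ from $Y\cap Q^\circ$. By maximality of the separated subset, these additional points are covered by $k$ balls of radius $4R$. Hence
\[
|Z(Y)\cap Q|\le C(\eta|Q|+kR^3)\le C\eta|Q|.
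\]
Since $|\phi_Q|$ is constant on $Q$, we get from~\eqref{eq:Pi} that
\begin{equation}\label{eq:bad}
\one_{Z(Y)}\le2\,\Pi\one_{Z(Y)}\Pi+2(1-\Pi)\le C\eta\cR.
\end{equation}

Let $X=\{x_1,\dots,x_N\}$ consist of distinct points and put $X_j=X\setminus\{x_j\}$. Call $x_j$ \emph{good} if $x_j\notin Z(X_j)$, and let $g_Q$ be the number of good points in $Q$. If $m_Q(X)<k$, then $m_Q(X_j)<k$ for all $j$, so the good points of $Q$ form a separated subset of $Q^\circ$. In all cases, therefore, $m_Q(X)\ge\min\{g_Q,k\}$. As $m_Q(X_j)\ge m_Q(X)-1$,
\[
\sum_{j:\,x_j\in Q}m_Q(X_j)\ge\omega(g_Q)\ge\omega(n_Q)-2k(n_Q-g_Q).
\]
We apply~\eqref{eq:onebody} and~\eqref{eq:bad} in the variable $x_j$ with $Y=X_j$, and sum over $j$. The particles which are not good cost at most
\[
\frac{8\pi ak}{|Q|}\sum_Q(n_Q-g_Q)\le CK\eta\,a\rho\sum_j\cR_j\le C\eps\,(a\rho N+H_N).
\]
This proves the lemma.
\end{proof}

\section{Passing to a classical field: Proof of Lemma~\ref{lem:lower}}\label{sec:lower}

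We keep the notation of Section~\ref{sec:cells}. Let $L$ be large with $N=\rho L^3$ an integer, and let $\langle\cdot\rangle$ be the expectation in an $N$-particle state of finite energy in $\Lambda_L$. The number $d$ of cells meeting $\Lambda_L$ satisfies $d\le2\eta N$. Only these cells are considered below.

\medskip

\noindent{\bf The de Finetti measure.} Let $c_Q$ be the annihilation operator of $\phi_Q$. Let $\Gamma_0$ be the state on the Fock space of these $d$ modes obtained by tracing out the other modes. For $w=\sum_Qw_Q\phi_Q$, let $\Xi_w$ be the normalized coherent state. Then $\pi^{-d}\langle\Xi_w,\Gamma_0\Xi_w\rangle$ is a probability density on $\mathbb C^d$, whose expectation we denote by $\bE$. The resolution of the identity by coherent states gives
\begin{equation}\label{eq:Husimi}
\bE\big[\overline{w_Q}w_{Q'}\big]=\langle c_Q^*c_{Q'}\rangle+\delta_{QQ'},\qquad\bE\big[F(|w_Q|^2)\big]=\big\langle\widetilde F(c_Q^*c_Q)\big\rangle,
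\end{equation}
where $\widetilde F(n)=\frac1{n!}\int_0^\infty F(s)s^ne^{-s}\,ds$.

For $F(s)=s\min\{s,k\}$ we have
\[
\widetilde F(n)\le(n+1)\min\{n+2,k\}\le\omega(n)+4n+2.
\]
The operators $c_Q^*c_Q\le n_Q$ commute and $\omega$ is nondecreasing. As $k=K\rho|Q|$, we find
\[
\bE\int|w|^2\min\{|w|^2,K\rho\}\le\frac1{|Q|}\sum_Q\langle\omega(n_Q)\rangle+C\eta\rho N.
\]
For the kinetic term, \eqref{eq:Husimi} gives $\bE\langle w,h_Kw\rangle\le\langle\sum_j(\Pi h_K\Pi)_j\rangle+Ka\rho\,d$. By~\eqref{eq:Pi},
\[
\Pi h_K\Pi\le(1+\eps)h_K+2\eps^{-1}Ka\rho(1-\Pi)\le(1+\eps)h_K+C\eps a\rho\,\cR.
\]
Together with Lemma~\ref{lem:cell}, this proves the first of the two bounds
\begin{equation}\label{eq:classical}
\bE\,\cE_K(w)\le(1+C\eps)\langle H_N\rangle+C\eps a\rho N,\qquad
\bE\|w\|^2\ge N-C\eps\Big(N+\frac{\langle H_N\rangle}{a\rho}\Big).
\end{equation}
The second follows from $\bE\|w\|^2\ge\langle\sum_j\Pi_j\rangle$ and~\eqref{eq:Pi}.

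\medskip

\noindent{\bf Comparison with the GP energy.} Let $\mu$ be the slope of a supporting line of $\eGP(\cdot,B)$ at $\rho$. By convexity and~\eqref{eq:GP-bounds}, $ca\rho\le\mu\le Ca\rho$. Let $L'=(1+\eps)L$. Choose $0\le\chi\le1$ supported in $\Lambda_{L'}$, equal to $1$ on the $d$ cells, with $|\nabla\chi|\le C/(\eps L)$. To each $w$ associate $u$ by Lemma~\ref{lem:trunc}. For $L$ large, independently of $w$,
\[
\cE(\chi u)\le(1+\eps)\cE(u)+\frac{C\|u\|^2}{\eps^3L^2}\le(1+C\eps)\cE_K(w)+\eps\mu\|w\|^2.
\]
Since $\chi w=w$, we also have
\[
\mu\|\chi u\|^2\ge(1-\eps)\mu\|w\|^2-\frac\mu\eps\|u-w\|^2\ge(1-\eps)\mu\|w\|^2-C\eps\,\cE_K(w).
\]
By~\eqref{eq:tiling}, $\cE(\chi u)\ge L'^3(\eGP(\rho,B)-\mu\rho)+\mu\|\chi u\|^2$. Hence, for every $w$,
\[
(1+C\eps)\cE_K(w)\ge L'^3\big(\eGP(\rho,B)-\mu\rho\big)+(1-2\eps)\mu\|w\|^2.
\]
Taking the expectation and inserting~\eqref{eq:classical}, we arrive at
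\[
(1+C\eps)\langle H_N\rangle\ge L^3\big(\eGP(\rho,B)-C\eps a\rho^2\big).
\]
We let $L\to\infty$, use~\eqref{eq:GP-bounds} and rename $\eps$. \qed

\section{Correlated trial states: Proof of Lemmas~\ref{lem:upper1} and~\ref{lem:upper2}}\label{sec:upper}

\subsection{Short-range correlations}

Let $\psi(x)$ be the annihilation field. For a Fock space state $\Gamma$ we define
\begin{align*}
\rho_1(x)&=\langle\psi(x)^*\psi(x)\rangle,&\rho_2(x,y)&=\langle\psi(y)^*\psi(x)^*\psi(x)\psi(y)\rangle,\\
\tau_1(x)&=\langle D\psi(x)^*\cdot D\psi(x)\rangle,&\tau_2(x,y)&=\langle\psi(y)^*D\psi(x)^*\cdot D\psi(x)\psi(y)\rangle.
\end{align*}
Let $b>R_0$, extend the minimizer $f_b$ of~\eqref{eq:scatt} by $1$, and put $W=2|\nabla f_b|^2+vf_b^2$. This function is supported in $\{|x|\le b\}$ and $\int W=8\pi a/(1-a/b)$. We set
\[
T=\int\tau_1,\qquad I=\frac12\iint W(x-y)\rho_2(x,y)\,dx\,dy,
\]
\[
T_b=\min\Big\{T,\iint_{|x-y|\le b}\tau_2\Big\},\qquad N_b=\iint_{|x-y|\le b}\rho_2.
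\]

\begin{lemma}[\textbf{Inserting the scattering solution}]\label{lem:dress}\mbox{}\\
Let $\Gamma$ be a state in a cube, with Dirichlet conditions, such that $T$, $I$ and $\langle\cN^2\rangle_\Gamma$ are finite. There is a state $\Gamma'$ in the same cube with
\[
\langle H\rangle_{\Gamma'}\le T+I+2\sqrt{T_bI},\qquad0\le\langle\cN\rangle_\Gamma-\langle\cN\rangle_{\Gamma'}\le\sqrt{\langle\cN^2\rangle_\Gamma N_b}.
\]
\end{lemma}

\begin{proof}
We may assume that $\Gamma$ commutes with $\cN$. As a variant of Dyson's factor~\cite{Dyson-57}, take $F=\min_{i<j}f_b(x_i-x_j)$, with $F=1$ if there are fewer than two particles. Let $\Gamma'$ be $F\Gamma F$, with the missing weight put on the vacuum. Almost everywhere, the gradient of $F$ is that of a single function $f_b(x_i-x_j)$. Thus
\[
\sum_i|\nabla_iF|^2+\sum_{i<j}v(x_i-x_j)F^2\le\sum_{i<j}W(x_i-x_j).
\]
For a wave function $\Phi$ we have $|D_i(F\Phi)|\le|D_i\Phi|+|\nabla_iF||\Phi|$. Moreover $\nabla_iF=0$ unless some other particle is within distance $b$ of $x_i$. The energy bound follows by the Cauchy--Schwarz inequality. The loss of particles is $\langle\cN(1-F^2)\rangle_\Gamma$, and $(1-F^2)^2\le\sum_{i<j}\one(|x_i-x_j|\le b)$.
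\end{proof}

To confine a state to a cube we use localization in Fock space~\cite{Lewin-11}. For every state $\Gamma$ and every function $0\le\chi\le1$ there is a state $\Gamma_\chi$ whose reduced density matrices are $\chi^{\otimes n}\Gamma^{(n)}\chi^{\otimes n}$. In the four densities above, this amounts to replacing $\psi$ by $\chi\psi$.

\subsection{Squeezed condensate: Proof of Lemma~\ref{lem:upper1}}

Let $\eps$ be small and $K$ as in Lemma~\ref{lem:trunc}. Put
\[
b=R_0/\eps,\qquad L_0=\eps^{-2}(a\rho)^{-1/2}.
\]
We take $\rho$ and $B$ small, depending on $\eps$ and $v$. Choose $\Lambda=\Lambda_L$ with $L\ge L_0/\eps$, and $w\in H^1_0(\Lambda)$ with $\|w\|^2=\rho|\Lambda|$ and $\cE(w)\le(1+\eps)\eGP(\rho,B)|\Lambda|$. Lemma~\ref{lem:trunc} provides $u$ with $|u|^2\le4K\rho$ and
\begin{equation}\label{eq:u}
\cE(u)\le(1+C\eps)\eGP(\rho,B)|\Lambda|,\qquad(1-C\eps)\rho|\Lambda|\le\int_\Lambda|u|^2\le\|u\|^2\le\rho|\Lambda|.
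\end{equation}

\medskip

\noindent{\bf The pair function.} Let $t=c_0/(a\rho)$, $S=S_t$ and $\sigma=\sigma_t$. Denote by $D'$ and $S'$ the operators $D$ and $S_{t/2}$ for the field $2B$. From~\eqref{eq:D} and~\eqref{eq:Mehler},
\begin{equation}\label{eq:square}
D'(u^2)=2uDu,\qquad S(x,y)^2=2^{-3/2}\sigma\,S'(x,y).
\end{equation}
Put $U=S'(u^2)$. By~\eqref{eq:heat} and~\eqref{eq:u},
\[
\|U-u^2\|_1\le C\sqrt t\,\|u\|\|Du\|\le C\sqrt{c_0}\,\rho|\Lambda|.
\]
We fix the universal constant $c_0$ so that $\int_\Lambda|U|\ge\rho|\Lambda|/2$. Let $g=\one_\Lambda U/|U|$, with $g=0$ where $U=0$, and define
\[
\kappa(x,y)=-\theta\int S(x,x')S(y,x')g(x')\,dx',\qquad\theta=c_1\min\{1,\rho/\sigma\},
\]
where $c_1\le1$ will be a small universal constant. As an operator, $\kappa=-\theta SgS^{\sf T}$ is Hilbert--Schmidt, and its operator norm is at most $\theta$. By~\eqref{eq:square},
\begin{equation}\label{eq:diag}
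\int\overline{u(x)}^2\kappa(x,x)\,dx=-2^{-3/2}\theta\sigma\int_\Lambda|U|\le-c\,\theta\sigma\rho|\Lambda|.
\end{equation}

We need this estimate slightly off the diagonal. The moduli of $S(x,x')$, $D_xS(x,x')$ and $\nabla_{A,x}S(x,x')$ depend only on $x-x'$. Their squared $L^2$ norms in either variable are the diagonal values of $e^{-2th}$, $he^{-2th}$ and $(h+B)e^{-2th}$. These are at most $\sigma$, $\sigma/t$ and $(B+1/t)\sigma$, respectively. Hence
\[
|\kappa(x,y)|\le\theta\sigma,\qquad|\nabla_{A,y}\kappa(x,y)|\le C\theta\sigma\sqrt{B+a\rho}.
\]
We have $\nabla_y(\overline{u(y)}\kappa)=\overline{\nabla_Au(y)}\,\kappa+\overline{u(y)}\,\nabla_{A,y}\kappa$ and $\|\nabla_Au\|^2\le C(B+a\rho)\rho|\Lambda|$. Integrating along a segment, we find for $|r|\le b$ that
\begin{equation}\label{eq:offdiag}
\operatorname{Re}\int\overline{u(x)u(x+r)}\,\kappa(x,x+r)\,dx\le-\big(c-Cb\sqrt{B+a\rho}\big)\theta\sigma\rho|\Lambda|\le-\frac c2\,\theta\sigma\rho|\Lambda|.
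\end{equation}

\medskip

\noindent{\bf The squeezed state.} Let $\Gamma$ be the pure state obtained by applying to the vacuum the unitary operator
\[
\exp\Big(\int(u\psi^*-\overline u\psi)\Big)\exp\Big(\frac12\iint(\kappa\,\psi^*\psi^*-\overline\kappa\,\psi\psi)\Big).
\]
In this state $\psi-u$ is centered and obeys Wick's rule. Its one-body and pairing kernels are
\[
\gamma=\sinh^2\sqrt{\kappa\kappa^*},\qquad\alpha=\sum_{n\ge0}\frac{4^n}{(2n+1)!}(\kappa\kappa^*)^n\kappa.
\]
Expanding the series shows that $\gamma=\theta^2S\one_\Lambda M_1\one_\Lambda S$ and $\alpha-\kappa=\theta^3S\one_\Lambda M_2\one_\Lambda S^{\sf T}$, with operators $M_1,M_2$ of norm at most $C$. Let $s(x)$ and $s_1(x)$ be the $L^2(\Lambda)$ norms of $S(x,\cdot)$ and $D_xS(x,\cdot)$. Then
\[
s^2\le\sigma,\qquad\int s^2\le\sigma|\Lambda|,\qquad\int s_1^2\le Ca\rho\,\sigma|\Lambda|,
\]
and
\begin{equation}\label{eq:kernels}
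\theta^{-1}|\alpha(x,y)|+\theta^{-2}|\gamma(x,y)|+\theta^{-3}|(\alpha-\kappa)(x,y)|\le Cs(x)s(y).
\end{equation}
When a field $\psi$ is replaced by $D\psi$, the corresponding factor $s$ becomes $s_1$. In particular,
\[
T\le\|Du\|^2+C\theta^2\sigma a\rho|\Lambda|.
\]
Wick's rule gives
\begin{align*}
\rho_2(x,y)&=|u(x)u(y)+\alpha(x,y)|^2+|u(x)|^2\gamma(y,y)+|u(y)|^2\gamma(x,x)\\
&\quad+2\operatorname{Re}\big(\overline{u(x)}u(y)\gamma(x,y)\big)+\gamma(x,x)\gamma(y,y)+|\gamma(x,y)|^2\\
&\le|u(x)u(y)|^2+2\operatorname{Re}\big(\overline{u(x)u(y)}\kappa(x,y)\big)\\
&\quad+C\theta^2\sigma\big(|u(x)|^2+|u(y)|^2+s(x)^2\big).
\end{align*}
We integrate against $W(x-y)/2$, using Young's inequality for the first term and~\eqref{eq:offdiag} for the second. As $a/b\le\eps$,
\[
T+I\le(1+2\eps)\cE(u)-a\,\theta\sigma\rho|\Lambda|\Big(c-C\theta\big(1+\sigma/\rho\big)\Big).
\]
Since $\theta(1+\sigma/\rho)\le2c_1$, we can fix $c_1$ so that the last bracket is at least $c/2$. By~\eqref{eq:sigma}, $\sigma\ge cB\sqrt{a\rho}=c\rho/\nu$, so that $\theta\sigma\ge c\rho/(1+\nu)$. Therefore
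\begin{equation}\label{eq:TI}
T+I\le\Big(1+C\eps-\frac c{1+\nu}\Big)\eGP(\rho,B)|\Lambda|.
\end{equation}
It is important that $c$ does not depend on $K$ here.

For the remaining errors, crude bounds suffice. From $\theta\sigma\le\rho$ and~\eqref{eq:kernels},
\begin{equation}\label{eq:crude}
|u|^2\le\rho_1\le CK\rho,\qquad\int\rho_1\le C\rho|\Lambda|,\qquad\rho_2\le CK^2\rho^2.
\end{equation}
Wick's rule also gives $\tau_2(x,y)\le C\tau_1(x)\rho_1(y)+2|D_x\alpha(x,y)|^2$, whence
\begin{equation}\label{eq:tau2}
\iint_{|x-y|\le b}\tau_2\le CK\rho b^3\,a\rho^2|\Lambda|.
\end{equation}

\medskip

\noindent{\bf Localization.} Choose $0\le\chi\le1$ supported in $\Lambda_1$, with $\int\chi^2\ge1-\eps$ and $|\nabla\chi|\le C/\eps$. For $y\in\Lambda^+:=\Lambda_{L+L_0}$, let $\Gamma_y$ be the localization of $\Gamma$ by $\chi((\cdot-y)/L_0)$. We mark its quantities with an index $y$. By~\eqref{eq:u}, \eqref{eq:crude} and~\eqref{eq:tau2},
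\begin{align*}
\int_{\Lambda^+}(T_y+I_y)\frac{dy}{L_0^3}&\le(1+\eps)T+I+\frac{C\rho|\Lambda|}{\eps^3L_0^2}\le T+I+C\eps a\rho^2|\Lambda|,\\
\int_{\Lambda^+}T_{b,y}\frac{dy}{L_0^3}&\le2\iint_{|x-x'|\le b}\tau_2+\frac{CK^2\rho^2b^3|\Lambda|}{\eps^2L_0^2}\le CK^2\rho b^3\,a\rho^2|\Lambda|,\\
\int_{\Lambda^+}\langle\cN\rangle_y\frac{dy}{L_0^3}&\ge(1-\eps)\int_\Lambda\rho_1\ge(1-C\eps)\rho|\Lambda|.
\end{align*}
Furthermore, $\langle\cN^2\rangle_y\le C(K\rho L_0^3)^2$ and $N_{b,y}\le CK^2\rho^2b^3L_0^3$. The last quantity is $O(\sqrt\rho)$ for fixed $\eps$ and $v$.

We apply Lemma~\ref{lem:dress} to each $\Gamma_y$. For small $\rho$, each cube loses at most $\eps\rho L_0^3$ particles. By the Cauchy--Schwarz inequality in $y$, the terms $2\sqrt{T_{b,y}I_y}$ contribute at most $\eps a\rho^2|\Lambda|$ to the integrated energy. We now use~\eqref{eq:tiling} for each $\Gamma'_y$, average over $y\in\Lambda^+$, and use that $e$ is convex and nondecreasing. As $R_0\le\eps L_0\le\eps^2L$, we obtain from~\eqref{eq:TI}
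\[
e\big((1-C_1\eps)\rho,B\big)\le\Big(1+C\eps-\frac c{1+\nu}\Big)\eGP(\rho,B)
\]
with a universal $C_1$. Finally we replace $\rho$ by $\rho/(1-C_1\eps)$. This increases $\eGP$ and $\nu$ by a factor at most $1+C\eps$, and the lemma follows. \qed

\subsection{Laughlin states: Proof of Lemma~\ref{lem:upper2}}

Here the constants may depend on $p$ and $v$. Fix an integer $q\ge1$ with $2q+2\ge p$, and put
\[
b=2R_0,\qquad L=\frac{B}{2^{12}q\rho},\qquad n=\Big\lfloor\frac{BL^2}{64q}\Big\rfloor.
\]
Since $\rho\le aB^2$, both $L$ and $n$ are large when $B$ is small. Let $\Theta$ be the normalized Laughlin function~\cite{Laughlin-83} proportional to $\prod_{i<j}(\zeta_i-\zeta_j)^{2q}\prod_je^{-B|\zeta_j|^2/4}$, and let
\[
\Phi=\Theta(\zeta_1,\dots,\zeta_n)\prod_{j=1}^n\sqrt{2/L}\,\cos(\pi z_j/L)\,\one(|z_j|<L/2).
\]
Its kinetic energy is $\pi^2n/L^2$. The polynomial in $\Theta$ is homogeneous of degree $qn(n-1)$, so
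\[
\int|\zeta_1|^2|\Theta|^2=\frac2B\big(q(n-1)+1\big)\le\frac{L^2}{32}.
\]
We localize $\Phi$ by a function $\chi(\zeta)$ equal to $1$ for $|\zeta|\le L/4$ and to $0$ for $|\zeta|\ge L/2$, with $|\nabla\chi|\le C/L$. By Chebyshev's inequality, the resulting state in $\Lambda_L$ satisfies
\begin{equation}\label{eq:Laughlin}
T\le Cn/L^2,\qquad\langle\cN\rangle\ge n/2,\qquad\langle\cN^2\rangle\le n^2.
\end{equation}

\medskip

\noindent{\bf Close pairs.} We use a subharmonicity argument of a kind familiar for Coulomb gases~\cite{Ameur-18,Thoma-24}. Let $r=B^{-1/2}$. With $G$ as in~\eqref{eq:gauge}, the function $G_{x_1}\Theta(\cdot,\zeta_2,\dots,\zeta_n)$ is entire and has a zero of order $2q$ at each $\zeta_j$. Jensen's formula on the circle $|\zeta-\zeta_1|=r$ gives
\[
|\Theta|^2\prod_{j\ge2}\max\Big\{1,\frac r{|\zeta_1-\zeta_j|}\Big\}^{4q}\le\frac{e^{1/2}}{2\pi}\int_0^{2\pi}|\Theta(\zeta_1+re^{i\vartheta},\zeta_2,\dots)|^2\,d\vartheta.
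\]
The product is at least the number of $j\ge2$ with $|\zeta_1-\zeta_j|<r/2$. Integrating over all variables, we get
\[
(n-1)\int_{|\zeta_1-\zeta_2|<r/2}|\Theta|^2\le e^{1/2}.
\]
Next we apply the Schwarz lemma and the mean value inequality to $G_{x_2}\Theta$. For $|\zeta_1-\zeta_2|\le b\le r/4$ this yields
\[
|\Theta|^2\le C\Big(\frac br\Big)^{4q}\frac1{r^2}\int_{|\zeta-\zeta_2|<r/2}|\Theta(\zeta,\zeta_2,\dots)|^2\,d^2\zeta.
\]
The probability density of $z_1-z_2$ is at most $2/L$, and localization only decreases $\rho_2$. Hence, for $|y|\le b$,
\[
\int\rho_2(x,x+y)\,dx\le Cn\,\frac BL\,B^{2q}\le Cn\rho B^{2q}.
\]
Since $B^{2q+2}\le\rho$ and $n\le CB^3/\rho^2$, we conclude that
\[
I\le Cn\rho B^{2q}\le\frac{Cn}{L^2},\qquad N_b\le Cn\rho B^{2q}\le CB.
\]

\medskip

\noindent{\bf Conclusion.} For small $B$, Lemma~\ref{lem:dress} and~\eqref{eq:Laughlin} provide a state in $\Lambda_L$ with energy at most $Cn/L^2$ and at least $n/4$ particles on average. By our choice of $L$,
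\[
\frac{n/4}{(L+R_0)^3}\ge\frac{n}{32L^3}\ge\frac B{2^{12}qL}=\rho.
\]
Thus~\eqref{eq:tiling} gives $e(\rho,B)\le Cn/L^5\le C\rho^3/B^2$. \qed

\section{Combining the bounds: Proof of Theorems~\ref{thm:main} and~\ref{thm:order}}\label{sec:final}

\noindent{\bf Proof of Theorem~\ref{thm:main}.} Lemma~\ref{lem:upper1} is the bound~\eqref{eq:gain}. If $\nu_n$ has a bounded subsequence, this bound prevents the ratio of the energies from tending to $1$. If $\nu_n\to\infty$, then~\eqref{eq:hyp} holds with $a'=a$ for any given $\delta$ and all large $n$. Lemma~\ref{lem:lower} then shows that the lower limit of the ratio is at least $1$. \qed

\medskip

\noindent{\bf Proof of Theorem~\ref{thm:order}.} For $\rho\ge aB^2$ the upper bound follows from Lemma~\ref{lem:upper1} and~\eqref{eq:GP-bounds}. For $\rho\le aB^2$ it is Lemma~\ref{lem:upper2}.

For the lower bound, let $\delta_0$ be the constant of Lemma~\ref{lem:lower} for $\eps=1/2$, and take
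\[
a'=\min\{a,\ \delta_0^2\rho/B^2\}.
\]
The first condition in~\eqref{eq:hyp} holds by construction. The second holds for small $\rho$ and $B$, because $(a'/\rho)^{1/4}=\min\{(a/\rho)^{1/4},(\delta_0/B)^{1/2}\}$. Therefore
\[
e(\rho,B)\ge\tfrac12\,\eGP(\rho,B;a')\ge2\pi a'\rho^2,
\]
which is the claim. \qed

\appendix

\section{From Gross--Pitaevskii to Abrikosov}\label{sec:app}

We prove Corollary~\ref{cor:Ab}. By Theorem~\ref{thm:main} and~\eqref{eq:GP-bounds}, it suffices to establish the following fact. Statements of this type are known in Ginzburg--Landau theory~\cite{AftSer-07,FouKac-13}; we include a proof in our normalization.

\begin{lemma}[\textbf{Strong field limit of the GP energy}]\mbox{}\\
For every $r>0$,
\[
\liminf_{B/(a\rho)\to\infty}\frac{\eGP(\rho,B)}{4\pi a\rho^2}\ge\beta_r.
\]
\end{lemma}

\begin{proof}
Let $\lambda=B/(8\pi a\rho)$ and
\[
m_\lambda=\inf_{u\in H^1(\Sigma_r)}\frac1{|\Sigma_r|}\int_{\Sigma_r}\Big(\lambda|(\partial_1+i\partial_2+\zeta)u|^2+|u|^4-2\beta_r|u|^2\Big)\le0.
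\]
In~\eqref{eq:GP}, drop $|\partial_zu|^2$, divide $u$ by $\sqrt\rho$ and measure $\zeta$ in units of $\sqrt{2/B}$. Tiling each horizontal section by squares of side $r$ and using magnetic translations, we get
\[
\eGP(\rho,B)\ge4\pi a\rho^2\,(2\beta_r+m_\lambda).
\]
As $\lambda\to\infty$, almost minimizers $u_\lambda$ for $m_\lambda$ are bounded in $L^4$, and $(\partial_1+i\partial_2+\zeta)u_\lambda\to0$ in $L^2$. By interior ellipticity a subsequence converges in $L^2_{\rm loc}(\Sigma_r)$, hence in $L^2(\Sigma_r)$ thanks to the $L^4$ bound. For the limit $u$, the function $e^{|\zeta|^2/2}u$ is holomorphic. Let $s$ be the mean of $|u|^2$. Lower semicontinuity of the $L^4$ norm and the definition of $\beta_r$ give
\[
\liminf_{\lambda\to\infty}m_\lambda\ge\beta_r(s^2-2s)\ge-\beta_r.\qedhere
\]
\end{proof}

\end{document}
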